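# Mukai varieties with terminal singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify up to deformation the Gorenstein Fano varieties of dimension $n\ge4$ with terminal singularities and $-K=(n-2)H$. In every dimension there are exactly 50 families, and in dimension four 22 of them have no smooth member. The proof determines all extensions of a terminal Gorenstein Fano threefold.

**Contents.** 1. Introduction. 2. Extensions of Fano threefolds. 3. Special Fano threefolds. 4. First-order extensions. 5. Universal extensions. 6. Classification of Mukai varieties. Appendix A. The fifty families.

## 1. Introduction

When Fano varieties are ordered by index, projective spaces, quadrics and del Pezzo varieties are followed by Mukai varieties. In this paper we classify Mukai varieties with terminal singularities up to deformation.

**Definition 1.1.** A *Mukai variety* is a projective variety $X$ of dimension $n\ge3$ with terminal singularities such that
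$$-K_X=(n-2)H$$
for an ample Cartier divisor $H$. Its *genus* $g$ is defined by $H^n=2g-2$. A *Fano threefold* is a Mukai variety of dimension $3$.

Smooth Fano threefolds form 105 families [IP, MM], for which we use the standard labels. Smooth Mukai varieties of higher dimension were classified by Mukai [Mu], see also Wiśniewski [Wi], under a hypothesis later proved by Mella [Me]. For singular varieties of index $n-1$ there is the classification of Fujita [Fu] and Kuznetsov–Prokhorov [KP].

Much less is known for singular varieties of index $n-2$. In dimension $3$, Namikawa [Nam] proved that all of them are smoothable. In higher dimensions, Bayer, Kuznetsov and Macrì [BKM] classified those that are factorial, prime and of genus $g\ge6$. We make no assumption on factoriality, Picard number or the linear system $|H|$.

An intersection $Y$ of $n-3$ general members of $|H|$ is a Fano threefold. We call the family containing its smoothings the *type* of $X$, and we denote by $h$ the Hodge number $h^{1,2}$ of a smoothing. The types 2-1, 2-3, 2-5 and 2-10 will be called *exceptional*. They consist of blowups of del Pezzo threefolds of degree $d=1,2,3,4$ along elliptic curves. All other types are called *ordinary*.

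**Theorem 1.2.** *For every $n\ge4$, Mukai varieties of dimension $n$ form exactly 50 deformation families, and each family is irreducible. More precisely:*

1. *a type occurs in dimension $n$ if and only if $h>0$, which holds for 46 types;*
2. *each of the 42 ordinary types with $h>0$ gives one family;*
3. *each exceptional type gives two families, one of which consists of the products $\mathbb P^1\times V$ with a del Pezzo threefold $V$ if $n=4$, and of iterated cones over them if $n>4$.*

We deduce this from a description of all Mukai varieties with a given threefold section. Set $R(X)=\bigoplus_{m\ge 0}H^0(X,mH)$. An *extension* of a Fano threefold $Y$ is a Mukai variety $X$ together with sections $z_1,\dots,z_{n-3}$ of $H$ and an isomorphism $R(X)/(z_1,\dots,z_{n-3})\cong R(Y)$. For $k\ge1$ set
$$T_k(Y)=\operatorname{Ext}^1(\Omega_Y,\mathcal O_Y(-kH)),\qquad t_k=\dim T_k(Y),\qquad \mathbb T(Y)=\bigoplus_{k\ge1}T_k(Y).$$
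We regard $\mathbb T(Y)$ as an affine space on which $\mathbb G_m$ acts with weight $k$ on $T_k(Y)$.

**Theorem 1.3.** *Let $Y$ be a Fano threefold.*

1. *We have $t_1=h$. The numbers $t_k$ with $k\ge2$ depend only on the type, and the nonzero ones are as follows.*

| type | $t_2,t_3,\dots$ |
|---|---|
| 1-1 | 35, 20, 10, 4, 1 |
| 1-2 | 15, 5, 1 |
| 1-3, 1-11, 2-1 | 7, 1 |
| 2-2 | 6 |
| 1-4 | 3 |
| 1-5, 1-12, 2-3, 2-6, 2-8, 3-1 | 1 |

2. *If the type is ordinary, extensions of $Y$ of dimension $n\ge4$ correspond bijectively to nonzero $\mathbb G_m$-equivariant morphisms $\mathbb A^{n-3}\to\mathbb T(Y)$. All of them are pulled back from one graded deformation of $R(Y)$ over $\mathbb T(Y)$.*
3. *If the type is exceptional, the same holds with $\mathbb T(Y)$ replaced by the union of a hyperplane and a complementary line of weight $1$.*

Thus a Fano threefold, smooth or not, extends to a Mukai fourfold exactly when its smoothing has a nonzero intermediate Jacobian. We also obtain the four-dimensional counterpart of Namikawa's theorem.

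**Corollary 1.4.** *Every Mukai fourfold deforms to one with isolated singularities. It is not smoothable if and only if either it has exceptional type and is not a product $\mathbb P^1\times V$, or its type is one of*

1-11, 1-12, 1-13, 2-2, 2-4, 2-7, 2-8, 2-11, 2-15, 2-18, 3-1, 3-2, 3-3, 3-4, 3-6, 3-9, 3-14, 4-2.

We say that $X$ is a *cone* if $R(X)\cong R'[z]$ with $\deg z=1$.

**Corollary 1.5.** *For every $n\ge4$, the genera of Mukai varieties of dimension $n$ are exactly $2,\dots,17$ and $21$. If $X$ is not a cone and has an ordinary type not listed in Theorem 1.3(1), then $n\le h+3$, and this bound is attained.*

The link between extensions and deformations of negative weight goes back to Pinkham [Pi]. Beauville [Be] showed that smooth Fano threefolds through a given K3 surface depend on $h^{1,2}$ parameters. Ciliberto, Dedieu and Sernesi [CDS] constructed universal extensions of canonical curves and K3 surfaces of genus at least $11$ and Clifford index at least $3$. Explicit ones for non-primitive polarizations, including singular varieties from our list, appear in [CD]. The idea of deforming an extension when the space of first-order extensions has constant dimension is used in [DS]. Our main technical result is that this constancy holds in all weights and for all terminal Fano threefolds. It allows us to pass from explicit constructions for general threefolds to arbitrary ones.

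The paper is organized as follows. In §2 we construct the space of extensions and show that every nontrivial extension is terminal. In §3 we describe the threefolds that need separate treatment. In §4 we compute the numbers $t_k$, and in §5 we determine the space of extensions. The results stated above are proved in §6. Appendix A lists the families.

**Conventions.** We work over $\mathbb C$. A deformation family is a connected component of the moduli stack. We write $\Theta$ for tangent sheaves, and $\mathbb F(d_1,\dots,d_r)$, with $d_1\ge\dots\ge d_r\ge0$, for a rational scroll with tautological class $M$ and fiber $F$. Recall that terminal Gorenstein threefolds have isolated hypersurface singularities.

## 2. Extensions of Fano threefolds

In this section we translate the classification into a question about graded rings.

### 2.1. Threefold sections

We use the following known results.

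**Theorem 2.1.**

1. [Me] *A general member of $|H|$ on a Mukai variety of dimension $n\ge4$ is a Mukai variety.*
2. [Nam, JR2] *A Fano threefold has a smooth versal deformation space and is smoothable. Its Picard group is identified with that of the general fiber of a smoothing.*
3. [Nak, Ch. VI, §5] *A variety is terminal near a terminal Cartier divisor, and terminality is open in projective families.*

It follows that the type is well defined and is constant in families. It also follows that all Fano threefolds of a given type occur in one family over a smooth irreducible base, namely an open subset of a Hilbert scheme.

Let $O$ be a finitely generated positively graded algebra. A *graded deformation* of $R=R(Y)$ over $O$ is a flat graded $O$-algebra $\mathcal R$, in nonnegative degrees, with an isomorphism $\mathcal R/O_+\mathcal R\cong R$. The next lemma is an analogue of a criterion for almost del Pezzo varieties in [KP, §2.2].

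**Lemma 2.2.** *Let $\tilde X$ be a projective variety of dimension $n\ge4$ with canonical singularities and $-K=(n-2)H$, where $H$ is Cartier. Assume that sections $z_1,\dots,z_{n-3}$ of $H$ cut out a Fano threefold $Y$. Then $R(\tilde X)$ is a graded deformation of $R(Y)$ over $\mathbb C[z_1,\dots,z_{n-3}]$. If $n=4$, $\tilde X$ is terminal, and every prime divisor meets $Y$, this deformation is nontrivial.*

*Proof.* The class $H$ is ample on $Y$ and has no base points outside $Y$, so it is nef and big. By Kawamata–Viehweg vanishing and duality, $H^i(\tilde X,mH)=0$ for $0<i<n$ and all $m$. Hence every twist of the Koszul resolution of $\mathcal O_Y$ is exact on global sections. So the $z_i$ form a regular sequence in $R(\tilde X)$ with quotient $R(Y)$.

Under the last assumptions, $H^3\cdot D>0$ for every prime divisor $D$. Thus $\tilde X\to\operatorname{Proj}R(\tilde X)$ is small and its target is terminal. The cone over $Y$ is not terminal, because the blowup of its vertex is crepant. ∎

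### 2.2. Graded deformations

Reflexive forms on $Y$ extend to a resolution [GKKP], which is rationally connected. Since $\Theta_Y(-H)\cong\Omega_Y^{[2]}$ and $H$ is effective, we have
$$H^0(Y,\Omega_Y^{[1]})=0,\qquad H^0(Y,\Theta_Y(-kH))=0\quad(k\ge1).\tag{2.1}$$
In particular, $R(Y)$ has no derivations of negative degree.

The following is a relative version of Pinkham's construction. We include a proof because the affine cone over $Y$ may have non-isolated singularities.

**Proposition 2.3.** *Let $\mathcal Y\to U$ be a family of Fano threefolds over an affine variety. Graded deformations of $R(\mathcal Y)$ are represented by an affine $U$-scheme $\mathfrak B$ with a $\mathbb G_m$-action contracting it to a section. Its formation commutes with base change. The tangent space of a fiber $\mathfrak B(Y)$ at the origin is $\mathbb T(Y)$.*

*Proof.* Set $D=\mathcal O(U)$ and write $R(\mathcal Y)=D[x_i]/(f_j)$ with homogeneous $x_i$ and $f_j$. Choose a graded $D$-module complement $C$ to the ideal. Once lifts of the $x_i$ are chosen, a graded deformation over a $D$-algebra $O$ takes the form $O[x_i]/(f_j+g_j)$, with unique homogeneous $g_j\in O_+\otimes_D C$. The $g_j$ give an equivariant morphism to the vector bundle
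$$\mathbb A=\bigoplus_{k\ge1}\mathbb A_k,\qquad \mathbb A_k=\bigoplus_jC_{\deg f_j-k}.$$
The algebra defined over $\mathbb A$ by the universal $g_j$ is a quotient of $\mathcal O(\mathbb A)\otimes_D C$. Flatness amounts to the vanishing of all coefficients of elements of the kernel. It therefore defines a closed subscheme $\mathfrak E\subset\mathbb A$.

Changing the lifts by terms in $O_k\otimes C$ preserves the components of weight less than $k$. It changes the component of weight $k$ through the Jacobian map
$$J_k\colon\bigoplus_iC_{\deg x_i-k}\to\mathbb A_k,$$
which is injective on each fiber by (2.1). Let $\mathbb A'_k$ be a complement to its image. By induction on $k$, there is a unique choice of lifts for which the morphism lands in $\mathfrak B=\mathfrak E\cap\bigoplus\mathbb A'_k$. Thus $\mathfrak B$ represents the functor.

The tangent space of $\mathfrak B(Y)$ is $\bigoplus_{k\ge1}T^1(R)_{-k}$. Since $R$ has depth $4$ at the vertex, $T^1(R)$ can be computed on the punctured cone. Since $H^1(Y,mH)=H^2(Y,mH)=0$ for all $m$, this gives $T^1(R)_{-k}=T_k(Y)$, as in [Sc]. ∎

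By the graded Nakayama lemma, $\mathfrak B(Y)$ embeds equivariantly as a closed subscheme of $\mathbb T(Y)$. We call $Y$ *unobstructed* if $\mathfrak B(Y)=\mathbb T(Y)$. To prove this it suffices to find a graded deformation over an affine space of dimension $\dim\mathbb T(Y)$ with injective Kodaira–Spencer map.

**Corollary 2.4.** *The numbers $t_k$ are upper semicontinuous on $U$. If they are constant and a general member of the family is unobstructed, then $\mathfrak B\cong U\times\mathbb T$ locally on $U$.*

*Proof.* The $t_k$ are the fiber dimensions of the graded pieces of the conormal sheaf of the zero section. If they are constant, these pieces are locally free. Lifting bases gives locally a closed embedding $\mathfrak B\subset U\times\mathbb T$. Its image is dense and $U\times\mathbb T$ is reduced. ∎

### 2.3. Singularities of extensions

For an equivariant morphism $\varphi\colon\mathbb A^{n-3}\to\mathfrak B(Y)$, let $X_\varphi$ be the $\operatorname{Proj}$ of the induced deformation. The use of an extremal ray in the next proof follows Ishii [Is].

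**Proposition 2.5.** *The variety $X=X_\varphi$ has canonical singularities, $H=\mathcal O(1)$ is invertible, and $-K_X=(n-2)H$. Moreover, $X$ is terminal if and only if $\varphi\ne0$.*

*Proof.* The ring $R(Y)$ is Gorenstein with rational singularities, hence so is the deformed ring [El]. The sheaf $\mathcal O(1)$ is invertible along $Y$, and also wherever some $z_i$ is nonzero. This gives the first claim. If $\varphi=0$, then $X$ is an iterated cone over $Y$ and is not terminal.

Let $n=4$ and suppose that $X$ is not terminal. By Theorem 2.1(3) the non-terminal locus misses $Y$, so it is finite. Let $\pi\colon X'\to X$ be a crepant $\mathbb Q$-factorial terminalization [BCHM]. It contracts a divisor to a point $p$. The pullback of a general very ample divisor through $p$ is $N+E$, where $N$ is movable, $E>0$ and $\pi(E)=p$. After flops over $X$ we may assume that $N$ is $\pi$-nef. Then $E$ is nonpositive on all $H$-trivial curves.

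Since $X'$ is weak Fano, there is an extremal contraction $\psi\colon X'\to Z$ on whose fibers $E$ is ample. By the above, $H$ is $\psi$-ample too. As $H$ is trivial on $E$, the fibers meet $E$ in finite sets, so they have dimension at most $1$.

If $\psi$ were birational, we would have $R^1\psi_*\mathcal O=R^1\psi_*\omega=0$. An irreducible contracted curve $\ell$ would then satisfy $H^1(\mathcal O_\ell)=H^1(\omega_{X'}|_\ell)=0$. This forces $K\cdot\ell\ge-1$, which contradicts $K=-2H$. So the general fiber $\ell$ of $\psi$ is $\mathbb P^1$, and $H\cdot\ell=1$.

Let $E_0=E_{\rm red}$. Some nonzero section of $H$ vanishes at $p$, so $H-E_0$ is effective and $E_0\cdot\ell=1$. Over an open set $Z^\circ$ with complement of codimension at least $2$, the morphism $\psi$ is a $\mathbb P^1$-bundle. There $\pi^{-1}(Y)$ is a section disjoint from $E_0$, and $H-E_0=\psi^*L$. Hence $L$ is identified with $H$ on this section. The composition
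$$R(Y)\to\bigoplus_mH^0(Z^\circ,mL)\to R(X)$$
splits the restriction map. Therefore $R(X)=R(Y)[z]$ and $\varphi=0$.

For $n>4$ and $\varphi\ne0$ we use induction. A general member of $|H|$ through $Y$ is terminal, so the non-terminal locus of $X$ is finite. Each of its points lies on some member of $|H|$ through $Y$, and this member is canonical. By inversion of adjunction, every divisor over such a point has positive discrepancy. So $X$ is terminal. ∎

Thus extensions of $Y$ of dimension $n$ correspond to nonzero equivariant morphisms $\mathbb A^{n-3}\to\mathfrak B(Y)$.

## 3. Special Fano threefolds

In this section we collect explicit models of some Fano threefolds and compute their first-order extensions.

### 3.1. Anticanonical models

**Proposition 3.1.** *Every Fano threefold $Y$ satisfies one of the following.*

- (a) *$R(Y)$ is a complete intersection of degrees $(2,6)$, $(2,4)$, $(2,3)$ or $(2,2,2)$, in $\mathbb P(1^4,2,3)$, $\mathbb P(1^5,2)$, $\mathbb P^5$ or $\mathbb P^6$ respectively. The type is 1-1, 1-2, 1-3 or 1-4.*
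- (b) *$Y$ is a sextic in $\mathbb P(1^3,2,3)$, of type 1-11, or a double cover of $\mathbb P^1\times\mathbb P^2$ branched in bidegree $(2,4)$, of type 2-2.*
- (c) *$Y$ is the product of $\mathbb P^1$ with a smooth del Pezzo surface of degree $1$ or $2$.*
- (d) *$Y$ has type 2-1 or 2-3.*
- (e) *$Y$ has type 1-3 and is a double cover of the cone over the cubic scroll $\mathbb F(2,1)$.*
- (f) *$H$ is very ample, $g\ge5$, and $Y$ is the anticanonical image of a terminal divisor $\tilde Y\in|3M-(g-4)F|$ on $\mathbb F(d_1,\dots,d_4)$, where $\sum d_i=g-2$. Either $d_4\ge1$, or $(d_i)=(g-4,1,1,0)$ with $g\le7$ and the type is not 2-4.*
- (g) *$H$ is very ample, $g\ge6$, and the ideal of $Y$ is generated by quadrics.*

*Proof.* Canonical Gorenstein Fano threefolds on which $|H|$ has base points are listed in [JR1, Theorem 1.1]. Those in case (ii)(c) of that theorem are not terminal: their terminal modification contracts a nonzero divisor, denoted $B$ in [JR1, §§6–7]. The other cases give (a), (c) and (d).

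Suppose that $H$ is free but not very ample. By [PCS, Theorem 1.5], either $Y$ is a weighted complete intersection from (a) or (b), or it is the anticanonical model of a double cover
$$\tilde Y\to\mathbb F(d_1,d_2,d_3),\qquad \textstyle\sum d_i=g-1\ge3,$$
branched in a member of $|4M-2(g-3)F|$. Since $Y$ is terminal, $\tilde Y\to Y$ is small and $\tilde Y$ has isolated singularities. In particular $d_2\ge1$.

In fiber coordinates $y_i$, the branch divisor is not singular along $y_1=y_2=0$. So its equation contains a monomial $y_3^3y_i$, which gives $d_1+2d_2-d_3\le4$. The solutions are
$$(1,1,1),\quad(2,2,2),\quad(2,1,1),\quad(2,1,0),\quad(3,1,1).$$
In the last case the equation is divisible by $y_1$, so $\tilde Y$ is singular along a curve. The first three cases give (b), (c) and (d). In the fourth, $g=4$ and $H$ is free, so the type is 1-3 or 2-2.

Suppose that $H$ is very ample and that neither (a) nor (g) holds. By the Noether–Enriques–Petri theorem and [PCS, Theorem 1.6], $Y$ is the anticanonical image of a divisor $\tilde Y$ in a projective bundle. Again $\tilde Y\to Y$ is small. This excludes the bundle over $\mathbb P^2$ in that theorem, and it excludes scrolls with $d_3=0$. If $d_4=0$, smoothness at the generic point of the contracted curve requires a monomial $y_4^2y_i$. Hence $d_1\ge g-4$ and $(d_i)=(g-4,1,1,0)$. Irreducibility of $\tilde Y$ then gives $g\le7$.

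It remains to exclude type 2-2 for $(2,1,0)$ and type 2-4 for $(2,1,1,0)$. Otherwise, by Theorem 2.1(2), the del Pezzo fibration of a smoothing gives a pencil of Cartier divisors on $Y$, of degree $2$ or $3$ respectively. On a general curve section it cuts the unique $g^1_2$ or $g^1_3$, so it is the pencil induced by $|F|$. But the base locus of that pencil is finite and nonempty, which is impossible for Cartier divisors on a threefold. ∎

### 3.2. Complete intersections

If $R(Y)=\mathbb C[x_i]/(f_j)$ is a complete intersection, then $Y$ is unobstructed and
$$t_k=\sum_j\dim R_{\deg f_j-k}-\sum_i\dim R_{\deg x_i-k}.\tag{3.1}$$
In case (a) this gives the numbers in Theorem 1.3.

More generally, let $Y$ be a complete intersection in a smooth toric variety $Z$, not necessarily complete, with $H$ restricted from $Z$. Let $P$ be the Cox ring of $Z$, let $D_i$ be the degrees of its variables, and let $L_j$ be the degrees of the equations $f_j$. The Euler and conormal sequences give an exact sequence of cohomology groups on $Y$:
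$$0\to\bigoplus_iH^0(D_i-kH)\to\bigoplus_jH^0(L_j-kH)\to T_k(Y)\to\bigoplus_iH^1(D_i-kH)\xrightarrow{\ \partial f\ }\bigoplus_jH^1(L_j-kH).\tag{3.2}$$
Let $T'_k\subset T_k(Y)$ be the image of $\bigoplus_jH^0(L_j-kH)$.

Assume that the $f_j$ form a regular sequence, that $R(Y)=\bigoplus_m(P/(f_j))_{mH}$, and that all sections of $L_j-kH$ come from $P$. Represent a homogeneous basis of $\bigoplus T'_k$ by polynomials $g_{j\alpha}$. Introduce variables $u_\alpha$, of degree $kH$ for basis vectors of weight $k$. The ring
$$P[u_\alpha]\big/\big(f_j+\textstyle\sum_\alpha u_\alpha g_{j\alpha}\big)\tag{3.3}$$
is flat over $\mathbb C[u_\alpha]$. Its part with degrees in $\mathbb ZH$ is a direct summand. It is therefore a graded deformation of $R(Y)$ over $\bigoplus T'_k$, with injective Kodaira–Spencer map.

**Example 3.2.** General threefolds of the following types have such models [IP, MM].

| type | model | $H$ | $\dim T'_1,\dim T'_2,\dots$ |
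|---|---|---|---|
| 1-11 | sextic in $\mathbb P(1^3,2,3)$ | $\mathcal O(2)$ | 21, 7, 1 |
| 1-12 | quartic in $\mathbb P(1^4,2)$ | $\mathcal O(2)$ | 10, 1 |
| 1-13 | cubic in $\mathbb P^4$ | $\mathcal O(2)$ | 5 |
| 1-14 | two quadrics in $\mathbb P^5$ | $\mathcal O(2)$ | 2 |
| 2-2 | double $\mathbb P^1\times\mathbb P^2$, branched in $(2,4)$ | $(1,1)$ | 20, 6 |
| 2-6 | divisor $(2,2)$ in $\mathbb P^2\times\mathbb P^2$ | $(1,1)$ | 9, 1 |
| 2-8 | double $\operatorname{Bl}_p\mathbb P^3$, branched in $-K$ | $-K/2$ | 9, 1 |
| 2-18 | double $\mathbb P^1\times\mathbb P^2$, branched in $(2,2)$ | $(1,2)$ | 2 |
| 3-1 | double $(\mathbb P^1)^3$, branched in $(2,2,2)$ | $(1,1,1)$ | 8, 1 |
| 3-2 | divisor $2N+(0,1)$ in $\mathbb P_{\mathbb P^1\times\mathbb P^1}(\mathcal O^2\oplus\mathcal O(1,1))$ | $N+(1,0)$ | 3 |

For weighted projective spaces, $Z$ is the smooth locus. For double covers, $Z$ is the total space of a line bundle. In the last row $N$ is the tautological class. There the assumptions follow from $H^1(Z,-H)=0$ and $H^1(Z,mH-Y)=0$ for $m\ge0$. In the other rows they are immediate.

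For all threefolds in case (b) of Proposition 3.1 the groups $H^1(Y,D_i-kH)$ vanish, so $T_k(Y)=T'_k$.

### 3.3. Exceptional types

Let $Y$ have the exceptional type corresponding to $d\in\{1,2,3,4\}$, so that $g=2d+1$. By Theorem 2.1(2), $\operatorname{Pic}Y$ has a basis $F,E$ coming from the del Pezzo fibration and the exceptional divisor of a smoothing. Set $A=F+E$. Then $H=A+F$, and $E$ is effective by semicontinuity. On an anticanonical surface we have $F^2=E^2=0$ and $F\cdot E=d$.

**Lemma 3.3.** *There is a terminal del Pezzo threefold $(V,A)$ of degree $d$ such that*
$$Y=\{s_0x_1=s_1x_0\}\subset\mathbb P^1\times V,$$
*where $x_0,x_1\in H^0(V,A)$ cut out a curve $\Gamma$.*

*Proof.* We first show that $F$ is free and $A$ is nef. For $d=1$ the system $|H|$ has base points, and this follows from [JR1, Theorem 1.1 and §8]. Let $d\ge2$. Then $H$ is free, and a general $S\in|H|$ is a smooth K3 surface.

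The surface $S$ has no elliptic pencil of degree less than $d$. Degrees $1$ and $2$ would make $Y$ unigonal or hyperelliptic [SD], and Proposition 3.1 excludes this in the relevant genera. If $d=4$, a pencil of degree $3$ would put $Y$ in case (f) with $d_4\ge1$. It would then have a Cartier divisor of degree $3$, whereas all degrees in $\operatorname{Pic}Y$ are divisible by $4$.

A reflection in a curve on which $F$ is negative lowers its degree. Hence $F|_S$ is the class of an elliptic pencil.

Suppose that $A\cdot l<0$ for a $(-2)$-curve $l\subset S$. Then $F\cdot l\ge2$ and $E\cdot l\le-3$. The reflection $E+(E\cdot l)l$ lies in the closed positive cone, but its product with $F$ is at most $d-6<0$. So $A|_S$ is nef. If it had base points, then $A|_S=(d+1)G+B$ with an elliptic pencil $G$ satisfying $A\cdot G=1$ [SD]. From $A\cdot F=d$ we would get $F\cdot G=0$, so $F=G$ and $d=1$. Thus $A|_S$ is free.

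For $D=F$ and $D=A$ we now have $H^1(S,D-kH)=0$ for $k\ge1$. By descending induction, $H^1(Y,D-kH)=0$ for $k\ge1$. So sections lift from $S$, and $|F|$ and $|A|$ have finite base loci. Hence the pencil $|F|$ is free and $A$ is nef.

Let $\sigma\colon Y\to V$ be the birational contraction defined by $A$. Since $A^2\cdot E=0$ and $-E$ is $\sigma$-ample, the exceptional locus is the support of $E$. We have $K_V=-2A$ and $K_Y=\sigma^*K_V+E$, so $V$ is a terminal del Pezzo threefold.

Let $e$ be the equation of $E$, let $s_0,s_1$ be a basis of $H^0(F)$, and set $x_i=es_i$. The equations $x_0=x_1=0$ define $\sigma(E)$ as a set, so they cut out a curve. The morphism from $Y$ to the blowup $\{s_0x_1=s_1x_0\}$ is finite and birational, and it identifies the dualizing sheaves. Its conductor is therefore trivial, and it is an isomorphism. ∎

By [Fu] or [KP, Theorem 1.2], $V$ is a weighted complete intersection $\{f_j=0\}$ as in the first four rows of Example 3.2, and it misses the singular points of the ambient space. So $Y$ is the toric complete intersection
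$$f_j(es_0,es_1,x_2,\dots)=0,$$
in variables $s_0,s_1,e,x_2,\dots$ of degrees $F,F,E,w_2A,\dots$, where $w_i\le3$. The quotient of the Cox ring by these equations is the extended Rees algebra of $(x_0,x_1)$. Moreover,
$$H^0(Y,mA-kH)=e^kH^0(V,(m-2k)A).$$
Thus §3.2 applies, and $T'_k\cong T_k(V)$.

**Lemma 3.4.** *We have $T_k(Y)=T'_k$ for $k\ge2$. The space $T'_1$ is the kernel of the linear form*
$$a\colon T_1(Y)\to H^1(Y,E-H)=H^1(Y,-2F)\cong\mathbb C,$$
*which is the obstruction to extending $e$ to first order.*

*Proof.* We use (3.2). By vanishing and the Künneth formula on $\mathbb P^1\times V$, the only other nonzero groups $H^1(D_i-kH)$ have $D_i=wA$ with $2\le k\le w$. They occur only for $d\le2$, where $V$ is a hypersurface.

Let $Q$ be the quotient of the coordinate ring of $V$ by $(x_0,x_1)$. For $k\ge2$ the restriction sequence gives
$$H^1(Y,mA-kF)=\operatorname{Coker}\Big(H^1(\mathcal O_{\mathbb P^1}(-k-1))\otimes H^0((m-1)A)\to H^1(\mathcal O_{\mathbb P^1}(-k))\otimes H^0(mA)\Big).$$
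This group surjects onto $H^1(\mathcal O_{\mathbb P^1}(-k))\otimes Q_m$, bijectively if $k=2$ or $m=0$.

For $d=2$, write $f=y^2+f_4(x)$. Then $\partial f$ is injective because $y\ne0$ in $Q$. For $d=1$, write $f=y^2+p^3+pf_4(x)+f_6(x)$. Injectivity for $k=3$ follows again from $y\ne0$. For $k=2$ it follows from the linear independence of $3p^2+f_4$ and $x_2y$ in $Q_4$. Finally, for $k=1$ the target of $\partial f$ vanishes. ∎

## 4. First-order extensions

In this section we show that the numbers $t_k$ depend only on the type.

### 4.1. Weight one

**Proposition 4.1.** *For every Fano threefold, $t_1=h$.*

*Proof.* By Serre duality $t_1=h^2(\Omega_Y)$. The sheaf $\Omega_Y$ is reflexive, since $Y$ is a local complete intersection that is smooth in codimension $2$. By (2.1) and duality, $h^0(\Omega_Y)=h^3(\Omega_Y)=0$. The conormal resolution shows that $\chi(\Omega_Y)$ is constant in a smoothing. Hence
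$$t_1-h^1(\Omega_Y)=h-\rho(Y).$$

Let $\pi\colon Y'\to Y$ be a log resolution that is an isomorphism over the smooth locus, with reduced exceptional divisor $G$. Kähler forms pull back to forms vanishing on the components of $G$. By reflexivity,
$$\Omega_Y=\pi_*\Omega^1_{Y'}(\log G)(-G).$$
The Leray sequence therefore embeds $H^1(\Omega_Y)$ into
$$H^1\big(Y',\Omega^1_{Y'}(\log G)(-G)\big)=\operatorname{Gr}^1_FH^2(Y',G;\mathbb C).$$
Since the singularities are isolated, $H^2(Y',G)=H^2(Y)$. This group has rank $\rho(Y)$ by the exponential sequence. Thus $t_1\le h$, and semicontinuity gives equality. ∎

### 4.2. Higher weights

**Proposition 4.2.** *For $k\ge2$, the numbers $t_k$ are those of Theorem 1.3(1).*

*Proof.* For general threefolds the table gives lower bounds. This follows from §3, except in type 1-5, where it suffices to add a constant to the equation of the quadric. By semicontinuity it remains to prove that the table gives upper bounds for every $Y$.

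We go through Proposition 3.1. Cases (a), (b) and (d) were computed in §3. In case (c) the Künneth formula gives $t_k=0$.

*Case (e).* A general $S\in|H|$ is a double cover of $\Sigma=\mathbb F(2,1)$, branched in a smooth curve $B\in|-2K_\Sigma|=|4M-2F|$. The restriction and normal sequences give
$$t_k\le\sum_{j\ge k}h^1(S,\Theta_S(-jH)).$$
The direct image of $\Theta_S$ is $\Theta_\Sigma(-\log B)\oplus\Omega_\Sigma$. By Bott vanishing on the toric surface $\Sigma$, we have $H^1(\Omega_\Sigma(-jM))=0$.

The group $H^1(\Theta_\Sigma(-jM))$ is dual to $H^1(\Omega_\Sigma((j-2)M+F))$, so it vanishes for $j\ge3$. For $j=2$, cup product with $c_1(B)$ is an isomorphism
$$H^0(\Sigma,F)\to H^1(\Omega_\Sigma(F))\cong H^0(\mathbb P^1,\mathcal O(1)),$$
because $B\cdot F\ne0$. Dually, $H^1(\Theta_\Sigma(-2M))\to H^1(\mathcal O_B(B-2M))$ is injective.

The sequence $0\to\Theta_\Sigma(-\log B)\to\Theta_\Sigma\to\mathcal O_B(B)\to0$ now gives, for $j\ge2$,
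$$h^1(\Theta_S(-jH))\le h^0(\Sigma,(4-j)M-2F).$$
The right side is $6$ for $j=2$, is $1$ for $j=3$, and vanishes for $j\ge4$. Thus $t_2\le7$, $t_3\le1$, and $t_k=0$ for $k\ge4$.

In the two remaining cases let $I$ be the ideal of the projectively normal embedding $Y\subset\mathbb P^{g+1}$. Then $T_k(Y)=\operatorname{Hom}(I,R)_{-k}$ for $k\ge2$. The space $T_1(Y)$ is the quotient of $\operatorname{Hom}(I,R)_{-1}$ by the derivatives $\partial_v$, where $v\in R_1^\vee$.

*Case (g).* Clearly $t_k=0$ for $k\ge3$. Take independent elements $\eta_1,\dots,\eta_r\in T_2(Y)$ with $r\le2$. They are linear forms on $I_2$. Let $\Lambda\subset R_1^\vee$ be the space of those $v$ with $\partial_vq=0$ for all $q\in\bigcap\ker\eta_i$.

At a point of $\mathbb P(\Lambda)\cap Y$, the embedding dimension of $Y$ would be at least $g+1-r\ge5$. So this intersection is empty. It is cut out in $\mathbb P(\Lambda)$ by $r$ quadrics, hence $\dim\Lambda\le r$.

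The elements $\sum l_i\eta_i$ with $l_i\in R_1$ form a space of dimension $r(g+2)$. If such an element equals $\partial_v$, then $v\in\Lambda$. Proposition 4.1 therefore gives
$$h\ge r(g+1).$$
All types with $g\ge6$ have $h\le10$, so $t_2\le1$. If $t_2=1$, the inequality leaves only the types 1-5, 1-12, 2-4, 2-6, 2-8 and 3-1. Type 2-4 does not occur, because its general member is not an intersection of quadrics.

*Case (f).* Let $I'\subset I$ be the ideal of the scroll. It is generated by the minors of a $2\times(g-2)$ matrix of linear forms whose rows have independent entries. Any three columns give a linear syzygy with independent coefficients. So every $\eta\in T_k(Y)$ with $k\ge2$ vanishes on $I'$.

Thus $\eta$ is a twisted section of the normal bundle of $Y$ in the scroll, away from the vertex. Since $\tilde Y$ is normal and $\tilde Y\to Y$ is small, we obtain
$$T_k(Y)\subset H^0\big(\mathbb F(d_1,\dots,d_4),(3-k)M-(g-4)F\big).$$
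This space vanishes unless $k=2$ and $d_4=0$. In that case its dimension is $3,1,1$ for $g=5,6,7$ respectively.

For $g=5$ the type is 1-4, since $H$ is very ample. For $g=6$ the type is 1-5. Let $g=7$ and $\eta\ne0$. An equality $l\eta=\partial_v$ forces $v$ to represent the vertex of the scroll or to be zero. So $h\ge g+1=8$, and the type is 2-6 or 3-1. ∎

## 5. Universal extensions

In this section we determine $\mathfrak B(Y)$.

### 5.1. Ordinary types

The first construction is an analogue of the maximal del Pezzo bundles of [KP, §4.1].

**Lemma 5.1.** *Let $Y=\operatorname{Bl}_\Gamma Z$, where $Y$ and $Z$ are smooth Fano threefolds, $h^{1,2}(Z)=0$, and $\Gamma$ is a smooth connected curve of genus $h>0$. If $t_k=0$ for $k\ge2$, then $Y$ is unobstructed.*

*Proof.* We have $\operatorname{Ext}^1(\mathcal I_\Gamma,\omega_Z)=H^0(\omega_\Gamma)$. Consider the universal extension
$$0\to H^0(\omega_\Gamma)^\vee\otimes\mathcal O_Z\to\mathcal F\to\mathcal I_\Gamma(-K_Z)\to0.$$
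Since $\omega_\Gamma$ is globally generated, $\mathcal F$ is locally free. The variety $\tilde X=\operatorname{Proj}\operatorname{Sym}\mathcal F$ has dimension $h+3$ and $-K=(h+1)H$, where $H$ is tautological. The $h$ given sections cut out $Y$. By Lemma 2.2 we obtain a linear map $H^0(\omega_\Gamma)\to\mathfrak B(Y)\subset T_1(Y)$. We must show that it is injective.

For $v\ne0$, consider the corresponding fourfold $\tilde X_v\subset\tilde X$. Over the complement of the finite set of zeros of $v$ it is a $\mathbb P^1$-bundle. Near a zero of order $m$ it is the hypersurface
$$\alpha u_1+\beta u_2+\tau^mu_3=0$$
in $Z\times\mathbb P^2$, where $\alpha,\beta,\tau$ are local coordinates and $\Gamma=\{\alpha=\beta=0\}$. Hence $\tilde X_v$ is terminal and $\operatorname{Cl}\tilde X_v=\operatorname{Pic}Z\oplus\mathbb ZH$. This group restricts isomorphically onto $\operatorname{Pic}Y$, so no prime divisor misses $Y$. By Lemma 2.2 the image of $v$ is nonzero. ∎

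**Lemma 5.2.** *Let $Y=\operatorname{Bl}_\Gamma Y_0$, where $Y$ and $Y_0$ are smooth Fano threefolds with $h>0$ and $\Gamma$ is a smooth rational curve. Assume that $t_k=0$ for $k\ge2$ on both. If $Y_0$ is unobstructed, then so is $Y$.*

*Proof.* Let $X_0$ be the extension of $Y_0$ given by the identity of $T_1(Y_0)$. It has dimension $h+3$, is terminal, and is smooth along $Y_0$. Lemma 2.2 applies to $\operatorname{Bl}_\Gamma X_0$ with the class $H-E$, where $E$ is the exceptional divisor.

Every fourfold section through $Y$ is the blowup along $\Gamma$ of a nontrivial extension of $Y_0$. It is therefore terminal, and all its prime divisors meet $Y$. So the resulting linear map $T_1(Y_0)\to T_1(Y)$ is injective. Both spaces have dimension $h$. ∎

**Proposition 5.3.** *Every Fano threefold of ordinary type is unobstructed.*

*Proof.* By §4 and Corollary 2.4 it suffices to treat a general threefold of each type. If $h=0$, then $\mathbb T(Y)=0$. The types with $h>0$ are listed in Appendix A.

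Types 1-1 to 1-4 are complete intersections. For the types in Example 3.2, comparison with §4 gives $T'_k=T_k(Y)$, so we can use (3.3).

In types 1-6 to 1-9, $Y$ is a linear section of a homogeneous variety of dimension $h+3=10,8,6,5$ respectively [Mu]. This gives a linear map $\mathbb A^h\to T_1(Y)$. It is injective because the homogeneous variety is not a cone.

In type 1-5, $Y$ is defined in $\operatorname{Gr}(2,5)$ by $l_1=l_2=q=0$. Consider the graded deformation
$$l_1=c_1,\qquad l_2=c_2,\qquad q+l+c_3=0,$$
where $l$ is a linear form on the $8$-dimensional space $W=\{l_1=l_2=0\}$. It has ten parameters of weight $1$ and one of weight $2$. The direction of weight $2$ is nontrivial. A trivial direction of weight $1$ comes from translation by some $v\in\wedge^2\mathbb C^5$, and the Plücker equations force $v\wedge W=0$. For $v\ne0$ the kernel of $v\wedge-$ has dimension at most $7$. So $v=0$, and the Kodaira–Spencer map is injective.

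Types 2-11, 2-16 and 3-4 are blowups of types 1-13, 1-14 and 2-18 along rational curves, so Lemma 5.2 applies. The remaining twenty types satisfy the assumptions of Lemma 5.1, with the threefolds $Z$ given in Appendix A. ∎

### 5.2. Exceptional types

We keep the notation of §3.3.

**Proposition 5.4.** *If $Y$ has exceptional type, then $\mathfrak B(Y)_{\rm red}$ is the union of the hyperplane $\{a=0\}$ and, in suitable graded coordinates, a complementary line. The nonzero points of this line correspond to $X=\mathbb P^1\times V$.*

*Proof.* By Lemma 3.4, the deformation (3.3) fills $\{a=0\}$. The class $A-F$ has no sections on $\mathbb P^1\times V$. So $e$ has nonzero image in $H^1(\mathbb P^1\times V,-2F)\cong H^1(Y,-2F)$, and this extension has $a\ne0$.

Conversely, let $(X,z)$ be a fourfold extension with $a\ne0$, and let $\hat X$ be its formal completion along $Y$. Since $H^i(Y,-kH)=0$ for $i=1,2$, the bundles $F$ and $A$ extend uniquely to $\hat X$, and $A+F=H$. Since $H^1(Y,F-kH)=H^1(Y,A-kH)=0$ for $k\ge1$, the sections $s_0,s_1,x_0,x_1$ extend as well. Then
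$$s_0x_1-s_1x_0=cz$$
for a constant $c$. If $c=0$, the section $x_0/s_0=x_1/s_1$ extends $e$. Hence $c\ne0$.

Since $X$ is Cohen–Macaulay and $Y$ is ample, line bundles on $X$ have the same sections on $X$ and on $\hat X$. So $(s_ix_j)$ is a matrix of sections of $H$ on $X$. It has rank $1$ outside $Y$, because $c\ne0$. It defines a map to $\mathbb P^1$ that is regular outside $Y$ and equals $(s_0:s_1)$ on $\hat X$. This map is therefore a morphism. Consequently $F$, $A$ and the four sections are defined on $X$.

The equations $x_0=x_1=0$ cut out the subscheme $E=\mathbb P^1\times\Gamma$ of $Y$. In particular, $A$ is nef on $X$. Thus $H^1(X,wA-H)=0$ for $w\ge0$, and all coordinates $x_i$ of $V$ extend to $X$.

The conormal bundle of $E$ in $X$ is $\mathcal O_E(-A)^{\oplus2}$, and $H^0(E,mA-F)=0$ for all $m$. So any section of $mA-F$ on $X$ vanishes to infinite order along $E$, and is zero. Each $f_j(x)$ is the product of $z$ with such a section. Hence $f_j(x)=0$ on $X$.

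We obtain a homomorphism $R(\mathbb P^1\times V)\to R(X)$. It takes $s_0x_1-s_1x_0$ to $cz$ and induces the identity of $R(Y)$, so it is an isomorphism. Thus the points with $a\ne0$ form one $\mathbb G_m$-orbit. Its closure projects isomorphically to the $a$-axis, so a graded change of coordinates makes it a line. ∎

## 6. Classification of Mukai varieties

In this section we prove the results stated in the Introduction.

*Proof of Theorem 1.3.* Part (1) is Propositions 4.1 and 4.2. By Lemma 2.2 and Propositions 2.3 and 2.5, extensions correspond to nonzero equivariant morphisms $\mathbb A^{n-3}\to\mathfrak B(Y)_{\rm red}$. Parts (2) and (3) now follow from Propositions 5.3 and 5.4. ∎

*Proof of Theorem 1.2.* Every Mukai variety is an extension of its general threefold section, and the type is constant in families. By Theorem 1.3 a type occurs exactly when $h>0$.

Fix an ordinary type with $h>0$, and let $U$ be an irreducible variety parameterizing all Fano threefolds of this type. By Corollary 2.4, locally on $U$ we have $\mathfrak B=U\times\mathbb T$. So the extensions of dimension $n$ are parameterized locally by
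$$U\times\Big(\bigoplus_kT_k\otimes\operatorname{Sym}^k\mathbb C^{n-3}\smallsetminus\{0\}\Big).$$
Hence they form one irreducible family.

For an exceptional type, a nonzero morphism $\varphi$ lands in exactly one of the two components of Proposition 5.4. The line gives $\mathbb P^1\times V$ and its iterated cones. The hyperplane gives the varieties defined by
$$f_j(es_0,es_1,x_2,\dots;\,ez_1,\dots,ez_{n-3})=0,$$
where the $f_j$ extend the equations of $V$ by $n-3$ variables of weight $2$. Each class is parameterized by an open subset of a vector space of equations, so it is irreducible.

It remains to see that the two classes do not meet under deformation. In a one-parameter family we may, locally and after a finite base change, choose the threefold sections and their equations from §3.3 in a family. Both components then form closed subvarieties of $\mathfrak B$, which meet only along the zero section. So a family of nonzero morphisms $\varphi$ cannot pass from one to the other.

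The total number of families is $42+2\cdot4=50$. ∎

*Proof of Corollary 1.4.* A general member of each family has a smooth ample divisor $Y$, so its singularities are isolated. By irreducibility, a fourfold is smoothable exactly when its family has a smooth member.

By [Mu, Wi], smooth Fano fourfolds of even index form 28 families:

- the nine prime families, of types 1-1 to 1-9, and the quadric, of type 1-14;
- nine families of products with $\mathbb P^1$, of types 2-1, 2-3, 2-5, 2-10, 2-14, 2-25, 3-7, 3-11 and 4-1;
- nine other families, of types 2-6, 2-9, 2-12, 2-13, 2-16, 2-17, 2-19, 2-23 and 2-28.

The remaining 22 families are those in the statement. ∎

*Proof of Corollary 1.5.* The genera are read from Appendix A. For the types in the second claim, $X=X_\varphi$ with $\varphi\colon\mathbb A^{n-3}\to\mathbb A^h$ linear. If $n>h+3$, then $\varphi$ has a kernel and $X$ is a cone.

Conversely, if $X$ is a cone, then $R(X)$ has a derivation $\delta$ of degree $-1$ whose image contains $1$. Applying $\delta$ to the equations shows that $(\delta z_i)\in\ker\varphi$. This vector is nonzero, since otherwise $\delta$ would descend to $R(Y)$, contradicting (2.1). So a bijective $\varphi$ gives a variety of dimension $h+3$ that is not a cone. ∎

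## Appendix A. The fifty families

The table lists all types with $h>0$, each followed by the pair $(g,h)$. The data on threefolds are taken from [IP, MM]. A star marks a family that has no smooth member in dimension $4$.

| construction | types |
|---|---|
| complete intersections | 1-1 (2,52), 1-2 (3,30), 1-3 (4,20), 1-4 (5,14) |
| Mukai's models | 1-5 (6,10), 1-6 (7,7), 1-7 (8,5), 1-8 (9,3), 1-9 (10,2) |
| Example 3.2 | 1-11\* (5,21), 1-12\* (9,10), 1-13\* (13,5), 1-14 (17,2), 2-2\* (4,20), 2-6 (7,9), 2-8\* (8,9), 2-18\* (13,2), 3-1\* (7,8), 3-2\* (8,3) |
| Lemma 5.2 | 2-11\* (10,5), 2-16 (12,2), 3-4\* (10,2) |
| Lemma 5.1, $Z=\mathbb P^3$ | 2-4\* (6,10), 2-9 (9,5), 2-12 (11,3), 2-15\* (12,4), 2-19 (14,2), 2-25 (17,1), 2-28 (21,1) |
| $Z$ a quadric | 2-7\* (8,5), 2-13 (11,2), 2-17 (13,1), 2-23 (16,1) |
| $Z$ the quintic del Pezzo threefold | 2-14 (11,1) |
| $Z=\mathbb P^1\times\mathbb P^2$ | 3-3\* (10,3) |
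| $Z$ the blowup of $\mathbb P^3$ along a line | 3-6\* (12,1) |
| $Z=\operatorname{Fl}(1,2;3)$ | 3-7 (13,1) |
| $Z=\mathbb P_{\mathbb P^2}(\mathcal O\oplus\mathcal O(2))$ | 3-9\* (14,3) |
| $Z=\operatorname{Bl}_p\mathbb P^3$ | 3-11 (15,1), 3-14\* (17,1) |
| $Z=(\mathbb P^1)^3$ | 4-1 (13,1) |
| $Z=\mathbb P_{\mathbb P^1\times\mathbb P^1}(\mathcal O\oplus\mathcal O(1,1))$ | 4-2\* (15,1) |
| Proposition 5.4, the line | 2-1 (3,22), 2-3 (5,11), 2-5 (7,6), 2-10 (9,3) |
| Proposition 5.4, the hyperplane | 2-1\*, 2-3\*, 2-5\*, 2-10\* |
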